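\documentclass{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sltwo}{\mathrm{SL}(2,\mathbb{Z})}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\sumstar}{\mathop{{\sum}^{\star}}}
\newcommand{\sumflat}{\mathop{{\sum}^{\flat}}}

\begin{document}

\title[The cubic moment of twisted $L$-functions]{The cubic moment of twists of Hecke--Maass $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,f_2,f_3$ be even Hecke--Maass cusp forms for $\sltwo$. After division by the normalized Gauss sum, the central values $L(\thalf,f_i\otimes\chi)$ are real. We prove that their product cancels with a power saving when it is summed over the even primitive characters of all conductors of size $Q$. This is the analogue for three cusp forms of the sixth moment of Dirichlet $L$-functions at the central point. We deduce the simultaneous nonvanishing of two twisted $L$-functions with the sign of one of them prescribed.
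\end{abstract}
\maketitle

\section{Introduction}

Das and Khan \cite{DK} proved that if $f$ is a Hecke--Maass form and $q$ is a large prime, then $L(\thalf,f\otimes\chi)L(\thalf,\chi)\neq0$ for some primitive character $\chi$ modulo $q$. For elliptic curves much more can be obtained from Galois conjugation \cite{Chi}. For Maass forms one relies on mean values of products of $L$-functions, and the difficulty grows with the total degree of the product. The degree in \cite{DK} is three. In degree four, the case of two cusp forms on $\mathrm{GL}(2)$ is settled for prime moduli \cite{BFKMM, KMS, BFKMMS}, and further cases are known on average over the modulus \cite{RY, LLL, GM}.

With an average over the modulus one can reach degree six. Conrey, Iwaniec and Soundararajan \cite{CIS} evaluated the sixth moment of Dirichlet $L$-functions with an additional integration along the critical line. Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR} removed the integration. Chen and Lin \cite{CL} treated the mean square of $L(\thalf,f\otimes\chi)L(\thalf,\chi)$ for holomorphic $f$, assuming Selberg's eigenvalue conjecture. Sharma \cite{Sh} treated a product of factors of degrees three, two and one. The last two works use moduli with a prescribed factorization.

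In all of these works, an $L$-function of degree three is multiplied by the complex conjugate of another one. The Gauss sums in the two root numbers then cancel, and the sum over characters produces a congruence, in which one can switch to the complementary divisor. A product of three cuspidal $L$-functions of degree two cannot be split in this way, and an odd power of the Gauss sum always remains. This is the case studied here.

For an even primitive character $\chi$ modulo $q$ and an even Hecke--Maass cusp form $f$ for $\sltwo$, put
\begin{equation*}
\omega_\chi=\frac{\tau(\chi)}{\sqrt q},\qquad Z_f(\chi)=\overline{\omega}_\chi\,L(\thalf,f\otimes\chi).
\end{equation*}
The functional equation shows that $Z_f(\chi)$ is real. If $f$ is replaced by the Eisenstein series whose coefficients are the divisor function, then $Z_f(\chi)^3$ becomes $|L(\thalf,\chi)|^6$. The symbol $\flat$ will restrict a sum to even primitive characters.

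\begin{thm}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $f_1,f_2,f_3$ be even Hecke--Maass cusp forms for $\sltwo$, not necessarily distinct, and let $W$ be a smooth function supported in $[1,2]$. Then
\begin{equation}\label{mainline}
\sum_{q}W\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}Z_{f_1}(\chi)Z_{f_2}(\chi)Z_{f_3}(\chi)\ll Q^{2-\delta}.
\end{equation}
The implied constant depends on $f_1,f_2,f_3$ and $W$.
\end{thm}

The large sieve gives the bound $Q^{2+\epsilon}$. When $f_1=f_2$, the sum of the absolute values of the terms is $\gg Q^{2-\epsilon}$ (see Section \ref{seccor}), so the saving comes from changes of sign. The theorem is unconditional, it includes all moduli, and there is no integration along the critical line.

The known second moments show that two twisted $L$-functions are often simultaneously nonzero. With Theorem \ref{main} we can also prescribe a sign.

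\begin{cor}\label{cor}
Let $f$ and $f'$ be even Hecke--Maass cusp forms for $\sltwo$, and fix a sign $\pm$. For every $\epsilon>0$ and all large $Q$, at least $Q^{2-\epsilon}$ even primitive characters $\chi$ with conductor in $[Q,2Q]$ satisfy
\begin{equation*}
L(\thalf,f\otimes\chi)\neq0\qquad\text{and}\qquad\pm Z_{f'}(\chi)>0.
\end{equation*}
\end{cor}

We do not prove that three given Maass forms have a common nonvanishing Dirichlet twist, which was the original aim of this work. The mean value \eqref{mainline} has no main term of size $Q^2$, so it does not answer that question. A main term should appear if the summand is multiplied by $\omega_\chi$. This creates terms with four Gauss sums and three variables of sizes between $Q^{2/3}$ and $Q$, and we have not been able to bound them.

The proof reduces \eqref{mainline} to sums of Kloosterman fractions $e(n_1n_2\overline c/d)$, where $n_1,n_2,c$ carry Hecke eigenvalues and $d$ is essentially the modulus. In the main range we apply Cauchy's inequality and Poisson summation to the variable $n_1n_2$, following an idea of Luo \cite{Luo}. The new step comes next. We index the resulting pairs of nearby fractions by matrices in $\sltwo$. For a fixed matrix, the two moduli are determined by the two values of $c$, and these values run over a lattice. The Voronoi formula in both variables then leads to a lattice whose shortest vector we can control. A related change of modulus underlies the estimate of Dasgupta, Leung and Young \cite{DLY} used in \cite{Sh}.

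When $c$ is not much larger than $Q$ we use reciprocity and Poisson summation in the modulus, as Sharma does in \cite[Section 2.3.2]{Sh}, and arrive at a ternary additive problem. When all three original sums are short we use the P\'olya--Vinogradov method, as in \cite{FKM}. The Kuznetsov formula is not needed.

\section{Preliminaries}

Throughout, $Q$ is large, and all lengths and moduli are bounded by a fixed power of $Q$. The letter $\epsilon$ stands for a small positive number whose value may change from line to line. Implied constants may depend on $\epsilon$, on $W$ and on the forms, but those occurring in exponents are absolute. A quantity is \emph{negligible} if it is $O(Q^{-100})$. We write $e(x)=e^{2\pi ix}$, $\|\cdot\|$ for the $\ell^2$-norm, and $S(m,n;c)$ for the Kloosterman sum. A star restricts a sum to primitive characters or to reduced residues.

A smooth function of one or more variables is \emph{$P$-inert} if each variable is supported in a fixed compact subset of $(0,\infty)$ and the derivatives of order $j$ are $O_j(P^j)$. Suppose that $P$ is at least a fixed positive power of $Q$. By Fourier inversion, a $P$-inert function is then, up to a negligible error, an integral of products of $P^2$-inert functions of one variable, against a measure of total variation $P^{O(1)}$. We call this \emph{separating variables}.

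\subsection{Orthogonality of characters}

For $(a,q)=1$ we have
\begin{equation}\label{orth}
\sumflat_{\chi\bmod q}\overline\chi(a)=\frac12\sum_\pm\sum_{\substack{dr=q\\ a\equiv\pm1\bmod d}}\mu(r)\varphi(d).
\end{equation}
For even primitive $\chi$ modulo $q$ we have $\omega_{\overline\chi}=\overline\omega_\chi$, and for every integer $m$,
\begin{equation}\label{gauss}
\overline\omega_\chi\,\chi(m)=\frac1{\sqrt q}\sumstar_{a\bmod q}\overline\chi(a)e\Big(\frac{am}q\Big).
\end{equation}
These identities and the large sieve inequalities are in \cite[Chapters 3 and 7]{IK}.

To deal with three Gauss sums, define
\begin{equation*}
K_q(n)=\frac1{q^2}\sumstar_{\chi\bmod q}\tau(\overline\chi)^3\chi(n).
\end{equation*}
Then $|K_q(n)|\le q^{1/2}$, and
\begin{equation}\label{Kq}
\sumflat_{\chi\bmod q}\overline\omega_\chi^{\,3}\chi(n)=\frac{\sqrt q}2\sum_\pm K_q(\pm n),\qquad
K_{q_1q_2}(n)=K_{q_1}(n\overline{q_2}^{\,3})K_{q_2}(n\overline{q_1}^{\,3}),
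\end{equation}
the latter for $(q_1,q_2)=1$.

\begin{lem}\label{PV}
Let $q$ be squarefree, $(a,q)=1$ and $M,N\le q$. For any complex numbers $\beta_n$,
\begin{equation*}
\sum_{m\le M}\Big|\sum_{n\le N}\beta_nK_q(amn)\Big|^2\ll q^\epsilon(M+Nq^{1/2})\|\beta\|^2.
\end{equation*}
\end{lem}

\begin{proof}
We may assume that $\beta$ is supported on integers prime to $q$. For a prime $p\nmid n$ we have $K_p(n)=(1-p^{-1})\mathrm{Kl}_3(n;p)+p^{-2}$, where
\begin{equation*}
\mathrm{Kl}_3(n;p)=\frac1p\sum_{xyz\equiv n\bmod p}e\Big(\frac{x+y+z}p\Big).
\end{equation*}
Deligne's work gives $|\mathrm{Kl}_3(n;p)|\le3$ and, for $p\nmid nn'$,
\begin{equation*}
\sumstar_{x\bmod p}\mathrm{Kl}_3(nx;p)\overline{\mathrm{Kl}_3(n'x;p)}\,e\Big(\frac{hx}p\Big)\ll p^{1/2}(p,n-n',h)^{1/2};
\end{equation*}
see the appendix to \cite{FI}, or \cite[Proposition 6.11]{Poly}. By \eqref{Kq} and completion,
\begin{equation*}
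\sum_{m\le M}K_q(amn)\overline{K_q(amn')}\ll q^\epsilon\big(Mq^{-1/2}(q,n-n')^{1/2}+q^{1/2}\big).
\end{equation*}
For fixed $n$, the sum of the right hand side over $n'\le N$ is $\ll q^\epsilon(M+Nq^{1/2})$. The lemma follows on opening the square.
\end{proof}

\subsection{Approximate functional equations}

Let $f$ be an even Hecke--Maass cusp form for $\sltwo$, with Hecke eigenvalues $\lambda_f(n)$ and Laplace eigenvalue $\frac14+T_f^2$, where $T_f>0$. We decompose $Z_f(\chi)$ into pieces each of which has its own functional equation.

\begin{lem}\label{afe}
There is a smooth function $V_f$ on $(0,\infty)$, with $y^jV_f^{(j)}(y)\ll_{j,B}(y+y^{-1})^{-B}$ for all $j,B\ge0$, such that the sums
\begin{equation*}
A_f(N,\chi)=\sum_{n\ge1}\frac{\lambda_f(n)\chi(n)}{\sqrt n}V_f\Big(\frac nN\Big)
\end{equation*}
satisfy, for all even primitive $\chi$ modulo $q$ and all $Y>0$,
\begin{equation}\label{flip}
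Z_f(\chi)=\int_0^\infty\overline\omega_\chi A_f(qY,\chi)\frac{dY}Y,\qquad
\overline\omega_\chi A_f(qY,\chi)=\omega_\chi A_f(q/Y,\overline\chi).
\end{equation}
\end{lem}

\begin{proof}
Put $\Gamma_f(s)=\pi^{-s}\prod_\pm\Gamma\big(\frac14+\frac{s\pm iT_f}2\big)$ and $G_f(s)=e^{s^2}\Gamma_f(0)/\Gamma_f(-s)$. The function
\begin{equation*}
\mathcal Z(s,\chi)=\overline\omega_\chi\,q^sG_f(s)L(\thalf+s,f\otimes\chi)
\end{equation*}
is entire and decays rapidly in vertical strips, as does $G_f$. The functional equation of $L(s,f\otimes\chi)$, whose root number is $\omega_\chi^2$, says that $\mathcal Z(s,\chi)=\mathcal Z(-s,\overline\chi)$. Define $V_f(y)=\frac1{2\pi i}\int_{(2)}G_f(s)y^{-s}ds$. The bounds for $V_f$ follow by moving the contour, and
\begin{equation*}
\overline\omega_\chi A_f(qY,\chi)=\frac1{2\pi i}\int_{(0)}\mathcal Z(s,\chi)Y^sds.
\end{equation*}
Mellin inversion at $s=0$ gives the first identity. The substitution $s\mapsto-s$ gives the second.
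\end{proof}

\subsection{Sums of Fourier coefficients}

We use the Rankin--Selberg bound, the bound of Kim and Sarnak \cite{KS}, and the bound for additive twists \cite[Theorem 8.1]{Iw}:
\begin{equation}\label{three}
\sum_{n\le x}\lambda_f(n)^2\ll x,\qquad\lambda_f(n)\ll n^{7/64+\epsilon},\qquad\sum_{n\le x}\lambda_f(n)e(\xi n)\ll x^{1/2+\epsilon}.
\end{equation}
The last is uniform in $\xi\in\mathbb R$. Divisibility conditions will be removed by the identities
\begin{align}
\label{hecke}\sum_{n\equiv0\bmod g}\lambda_f(n)F(n)&=\sum_{u\mid g}\mu(u)\lambda_f(g/u)\sum_{n}\lambda_f(n)F(gun),\\
\label{split}\mathbf 1_{g\mid n_1n_2}&=\sum_{g_1g_2g_3=g}\mu(g_3)\mathbf 1_{g_1g_3\mid n_1}\mathbf 1_{g_2g_3\mid n_2}.
\end{align}
The first is the Hecke relation. The second follows by putting $g_1=(g,n_1)$ and using M\"obius inversion.

\begin{lem}\label{wilton}
If $V$ is $P$-inert, then uniformly in $\xi\in\mathbb R$ and in positive integers $g,r$,
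\begin{equation*}
\sum_{(n,r)=1}\lambda_f(gn)e(\xi n)V\Big(\frac{gn}N\Big)\ll P\,r^\epsilon g^{-1/3}N^{1/2+\epsilon}.
\end{equation*}
\end{lem}

\begin{proof}
M\"obius inversion reduces this to the case $r=1$. Then \eqref{hecke}, \eqref{three} and partial summation give the bound $Pg^{7/64+\epsilon}(N/g)^{1/2+\epsilon}$.
\end{proof}

We shall often combine Lemma \ref{wilton} with the inequality
\begin{equation}\label{parseval}
\sum_{b\bmod d}\Big|\sum_{n\equiv b\bmod d}a_n\Big|^2=\frac1d\sum_{j\bmod d}\Big|\sum_na_ne\Big(\frac{jn}d\Big)\Big|^2\le\sup_\xi\Big|\sum_na_ne(\xi n)\Big|^2.
\end{equation}
Finally we need the Voronoi formula.

\begin{lem}\label{voronoi}
If $V$ is $P$-inert and $(a,v)=1$, then
\begin{equation*}
\sum_n\lambda_f(n)e\Big(\frac{an}v\Big)V\Big(\frac nN\Big)=\frac Nv\sum_\pm\sum_{n\ge1}\lambda_f(n)e\Big(\pm\frac{\overline an}v\Big)V^\pm\Big(\frac{nN}{v^2}\Big),
\end{equation*}
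where $V^\pm$ depends only on $V$ and $f$, and $y^j(V^\pm)^{(j)}(y)\ll_{j,B}P^j(1+y/P^2)^{-B}$ for all $j,B\ge0$.
\end{lem}

This is \cite[Theorem A.4]{KMV}. The functions $V^\pm$ are integrals of $V$ against Bessel functions of order $\pm2iT_f$, which are bounded. The stated estimates follow by integration by parts.

\section{Proof of Theorem \ref{main}}

Write $\lambda_i=\lambda_{f_i}$ and $A_i=A_{f_i}$. By Lemma \ref{afe}, the left hand side of \eqref{mainline} is the integral over $(0,\infty)^3$, against $\prod dY_i/Y_i$, of
\begin{equation*}
\mathcal M(Y_1,Y_2,Y_3)=\sum_qW\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}\overline\omega_\chi^{\,3}\prod_{i=1}^3A_i(qY_i,\chi).
\end{equation*}
By \eqref{flip} and the decay of $V_f$, the region where some $Y_i$ lies outside $[Q^{-2},Q^2]$ is negligible. It is therefore enough to save a fixed power of $Q$ over $Q^2$ in $\mathcal M$, uniformly in the $Y_i$. Applying \eqref{flip} to all three factors and replacing $\chi$ by $\overline\chi$, we see that $\mathcal M$ is unchanged when all the $Y_i$ are inverted. After relabelling the forms we may thus assume that
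\begin{equation}\label{order}
Y_1\le Y_2\le Y_3,\qquad Y_1Y_2Y_3\le1.
\end{equation}
In particular $Y_1Y_2\le1$. If $Y_3\le Q^{-11/20}$ we keep the three Gauss sums. Otherwise we remove two of them by applying \eqref{flip} to $A_3$.

\subsection{Terms with three Gauss sums}

\begin{lem}\label{short}
If \eqref{order} holds and $Y_3\le Q^{-11/20}$, then $\mathcal M\ll Q^{2-1/400+\epsilon}$.
\end{lem}

\begin{proof}
Fix $q$. Up to a negligible error, the sum over $\chi$ is
\begin{equation}\label{single}
\sumflat_{\chi\bmod q}\overline\omega_\chi^{\,3}\sum_{m\le Q^{9/10+\epsilon}}\alpha_m\chi(m)\sum_{n\le Q^{9/20+\epsilon}}\beta_n\chi(n),
\end{equation}
where $\alpha$ comes from $A_1A_2$, $\beta$ comes from $A_3$, and $\|\alpha\|,\|\beta\|\ll Q^\epsilon$. Write $q=q_1q_2$ with $q_1$ squarefree, $q_2$ squarefull and $(q_1,q_2)=1$.

There are $O(Q^{1-1/400})$ moduli with $q_2>Q^{1/200}$. For each of them, \eqref{single} is $O(Q^{1+\epsilon})$ by Cauchy's inequality and orthogonality. For the other moduli we use \eqref{Kq}, split $m$ and $n$ into classes modulo $q_2$, and apply Cauchy's inequality and Lemma \ref{PV} to the modulus $q_1$. This bounds \eqref{single} by
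\begin{equation*}
q_2^{5/2}Q^{1/2+\epsilon}\big(Q^{9/10}+Q^{19/20}\big)^{1/2}\ll Q^{1-1/80+\epsilon}.\qedhere
\end{equation*}
\end{proof}

\subsection{Terms with one Gauss sum}

Let $\ell\ge1$ and $\ell'\neq0$ be integers, and let $V_0,\dots,V_3$ be inert functions. Put $M=N_1N_2$ and
\begin{equation}\label{alphabeta}
\alpha_m=\sum_{\ell'n_1n_2=m}\lambda_1(n_1)\lambda_2(n_2)V_1\Big(\frac{n_1}{N_1}\Big)V_2\Big(\frac{n_2}{N_2}\Big),\qquad
\beta_c=\lambda_3\Big(\frac c\ell\Big)V_3\Big(\frac cC\Big),
\end{equation}
where $\lambda_3$ vanishes at non-integers. By \eqref{three}, $\|\alpha\|^2\ll Q^\epsilon M$ and $\|\beta\|^2\ll C$. Our main estimate concerns the sum
\begin{equation*}
\mathcal K=\sum_m\sum_{(c,d)=1}\alpha_m\beta_cV_0\Big(\frac dQ\Big)e\Big(\frac{m\overline c}d\Big).
\end{equation*}

\begin{prop}\label{key}
There are absolute constants $\rho,\delta_0>0$ with the following property. Let $P=Q^\rho$. Suppose that $V_0,\dots,V_3$ are $P$-inert, that $\ell,|\ell'|\le P$, and that
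\begin{equation}\label{ranges}
N_1,N_2\le PQ^2/C,\qquad M\le PCQ,\qquad C\le PQ^{31/20}.
\end{equation}
Then $\mathcal K\ll Q^{3/2-\delta_0}(MC)^{1/2}$.
\end{prop}

We prove this in the next subsection. Together with Lemma \ref{short}, the following consequence gives Theorem \ref{main}.

\begin{lem}
There is an absolute constant $\delta_1>0$ such that $\mathcal M\ll Q^{2-\delta_1}$ whenever \eqref{order} holds and $Y_3>Q^{-11/20}$.
\end{lem}

\begin{proof}
Apply \eqref{flip} to $A_3$, split the three sums by a smooth dyadic partition of unity, and separate variables. It then suffices to save a fixed power of $Q$ over $Q^2(MC)^{1/2}$ in
\begin{equation*}
\mathcal T=\sum_qV_0\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}\overline\omega_\chi\sum_m\alpha_m\chi(m)\sum_c\beta_c\overline\chi(c).
\end{equation*}
Here $\alpha$ and $\beta$ are given by \eqref{alphabeta} with $\ell=\ell'=1$, and the weights are $Q^\epsilon$-inert. The lengths $N_1,N_2,C$ are within a factor $Q^\epsilon$ of $QY_1,QY_2,Q/Y_3$. Hence $M\le Q^{2+\epsilon}$, and \eqref{ranges} holds with $Q^\epsilon$ in place of $P$.

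Let $\widehat\alpha(\xi)=\sum\alpha_me(m\xi)$. By \eqref{gauss}, \eqref{orth} and the formula $\varphi(d)=d\sum_{t\mid d}\mu(t)/t$,
\begin{equation}\label{Texp}
\mathcal T=\frac12\sum_\pm\sum_q\sqrt q\,V_0\Big(\frac qQ\Big)\sum_{dr=q}\sum_{t\mid d}\frac{\mu(r)\mu(t)}{rt}\sumstar_{a\bmod q}\widehat\alpha\Big(\pm\frac aq\Big)\sum_{\substack{(c,r)=1\\ ac\equiv1\bmod d}}\beta_c.
\end{equation}
By \eqref{parseval} and Lemma \ref{wilton}, the innermost sum has $\ell^2$-norm $O(Q^\epsilon(rC)^{1/2})$ as a function of $a$. Let $R\ge1$. By Cauchy's inequality and the large sieve, the terms with $rt>R$ contribute
\begin{equation*}
\ll Q^{1+\epsilon}\Big(\frac CR\Big)^{1/2}\Big(\sum_{q\ll Q}\ \sumstar_{a\bmod q}\Big|\widehat\alpha\Big(\frac aq\Big)\Big|^2\Big)^{1/2}\ll R^{-1/2}Q^{2+\epsilon}(MC)^{1/2}.
\end{equation*}

For $rt\le R$ we evaluate the sum over $a$. If $(c,d)=1$, M\"obius inversion gives
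\begin{equation*}
\sum_{\substack{a\bmod dr,\ (a,r)=1\\ ac\equiv1\bmod d}}e\Big(\frac{am}{dr}\Big)=\sum_{\substack{r_1r_2=r,\ r_2\mid m\\ (r_1,d)=1}}\mu(r_1)\,r_2\,e\Big(\frac{(m/r_2)\overline{r_1c}}d\Big).
\end{equation*}
Three conditions remain to be removed. For $r_2\mid n_1n_2$ we use \eqref{split} and \eqref{hecke}. For $(c,r)=1$ we use M\"obius inversion and \eqref{hecke}. For $t\mid d$ we note that $t$ is squarefree, so that $\mathbf 1_{t\mid d}=\sum_{t_1\mid t}\mu(t_1)\mathbf 1_{(t_1,d)=1}$, and we impose $(t_1,d)=1$ by multiplying both $\ell$ and $\ell'$ by $t_1$.

The terms of \eqref{Texp} with $rt\le R$ are now a linear combination of $R^{O(1)}$ sums of the form $\mathcal K$, with coefficients $\ll R^{O(1)}Q^{1/2}$. In these sums $\ell,|\ell'|\le R^{O(1)}$, and each of $Q,N_1,N_2,C$ has changed by a factor of at most $R^{O(1)}$. If $R$ is a small enough power of $Q$, Proposition \ref{key} applies and gives
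\begin{equation*}
\mathcal T\ll Q^{2+\epsilon}(MC)^{1/2}\big(R^{-1/2}+R^{O(1)}Q^{-\delta_0}\big).
\end{equation*}
Taking for $R$ a sufficiently small fixed power of $Q$ proves the lemma.
\end{proof}

\subsection{Sums of Kloosterman fractions}

We now prove Proposition \ref{key}. Let $\eta>0$ be a small absolute constant, and let $\rho$ be sufficiently small in terms of $\eta$. Factors $Q^\epsilon$ will be absorbed into $P^{O(1)}$. We write $F\preccurlyeq F'$ to mean $F\ll Q^{O(\eta)}F'$. Lemma \ref{wilton} gives
\begin{equation}\label{flat}
\sum_{(c,r)=1}\beta_{zc}\,e(\xi c)\ll P^{O(1)}z^{-1/3}C^{1/2},
\end{equation}
uniformly in $\xi\in\mathbb R$, $z\ge1$ and $r\le Q^{O(1)}$. There are three cases.

\medskip
{\bf Case I:} $C\ge Q^{1-\eta}$ and $M\le Q^{2-3\eta}$. Put
\begin{equation*}
H=Q^{2\eta},\qquad M_0=Q^2/H,\qquad X=HC/Q\ge1.
\end{equation*}
Then $\alpha_m$ is supported on $|m|\le M_0$. Fix an even Schwartz function $\Omega\ge0$ with $\Omega\ge1$ on $[-1,1]$ and with $\widehat\Omega$ compactly supported. By Cauchy's inequality,
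\begin{equation}\label{cauchy}
|\mathcal K|^2\le\|\alpha\|^2M_0\,\Sigma,\qquad
\Sigma=\frac1{M_0}\sum_{m\in\Z}\Omega\Big(\frac m{M_0}\Big)\Big|\sum_{(c,d)=1}\beta_cV_0\Big(\frac dQ\Big)e\Big(\frac{m\overline c}d\Big)\Big|^2.
\end{equation}

We open the square, calling the second pair of variables $c',d'$, and apply Poisson summation in $m$. For each coprime pair $(d,c)$, fix a matrix $\gamma\in\sltwo$ with bottom row $(d,c)$. Its upper left entry $a$ satisfies $a\equiv\overline c\bmod d$. As $\gamma'$ runs over all matrices in $\sltwo$ with bottom row $(d',c')$, the corresponding fraction $a'/d'$ runs over $\overline{c'}/d'+\Z$. This accounts for the dual variable in the Poisson formula. Write
\begin{equation*}
\gamma'=\gamma\sigma,\qquad\sigma=\begin{pmatrix}x&k\\ h&y\end{pmatrix}\in\sltwo.
\end{equation*}
Then $a/d-a'/d'=h/(dd')$, and
\begin{equation}\label{rel}
d'=xd+hc,\qquad c'=kd+yc,\qquad d=yd'-hc',\qquad c=xc'-kd'.
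\end{equation}
With $c'$ and $d'$ defined by \eqref{rel}, we obtain
\begin{equation*}
\Sigma=\sum_{\sigma\in\sltwo}\sum_{(c,d)=1}\Phi_\sigma(d,c),\qquad
\Phi_\sigma(d,c)=\beta_c\overline{\beta_{c'}}\,V_0\Big(\frac dQ\Big)\overline{V_0\Big(\frac{d'}Q\Big)}\,\widehat\Omega\Big(\frac{M_0h}{dd'}\Big).
\end{equation*}
We consider only those $\sigma$ for which $\Phi_\sigma$ does not vanish identically on $\Z^2$. Since $c,c'\asymp C$ and $d,d'\asymp Q$ on its support, these satisfy $h\ll H$ and $x,y\ll X$.

\smallskip
\emph{The terms with $h=0$.} Here $d'=d$ and $c'\equiv c\bmod d$. By \eqref{parseval} and \eqref{flat}, the contribution to $\Sigma$ is
\begin{equation}\label{s1}
\ll\sum_{d\asymp Q}\sum_{b\bmod d}\Big|\sum_{c\equiv b\bmod d}\beta_c\Big|^2\ll P^{O(1)}QC.
\end{equation}
By M\"obius inversion, the remaining terms add up to
\begin{equation*}
\sum_{z\ge1}\mu(z)\sum_{\sigma:\,h\neq0}\mathcal S(\sigma,z),\qquad\mathcal S(\sigma,z)=\sum_{(d,c)\in z\Z^2}\Phi_\sigma(d,c).
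\end{equation*}

\smallskip
\emph{The terms with $z>H^3$.} Fix $z$, $h$, and residues $x_0,y_0$ modulo $h$ with $x_0y_0\equiv1$. We use as variables $d_1=d/z$ and $d_1'=d'/z$, subject to $d_1'\equiv x_0d_1\bmod h$, together with $x\equiv x_0$ and $y\equiv y_0\bmod h$. By \eqref{rel},
\begin{equation*}
\frac cz=\frac{d_1'-xd_1}h,\qquad\frac{c'}z=\frac{yd_1'-d_1}h.
\end{equation*}
The sums over $x$ and $y$ are independent. In the first, $c/z$ runs over a residue class modulo $d_1$. For fixed $d_1$, each class arises from $O(1)$ values of $d_1'$, because $d_1'\ll d_1$. The same holds for the second sum with $d_1$ and $d_1'$ interchanged. Cauchy's inequality, \eqref{parseval} and \eqref{flat} now bound the total by $P^{O(1)}(Q/z)\,z^{-2/3}C$. Summing over $h$, $x_0$ and $z$, we find that the contribution to $\Sigma$ is
\begin{equation}\label{s2}
\ll P^{O(1)}H^2QC\sum_{z>H^3}z^{-5/3}\ll P^{O(1)}QC.
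\end{equation}

\smallskip
\emph{The terms with $z\le H^3$, $h\neq0$ and $k=0$.} Here $x=y=1$, $c'=c$ and $d'=d+hc$, so $0<|h|\ll Q/C$. Since $z\mid c$, the contribution to $\Sigma$ is
\begin{equation}\label{s3}
\ll Q^\epsilon\|\beta\|^2\cdot Q\cdot\frac QC\ll Q^{2+\epsilon}.
\end{equation}

\smallskip
\emph{The terms with $z\le H^3$ and $hk\neq0$.} We fix $\sigma$ and $z$, and use $c$ and $c'$ as variables. The map $(d,c)\mapsto(c/z,c'/z)$ is a bijection from $z\Z^2$ onto the lattice of pairs $(c_1,c_1')$ with $c_1'\equiv yc_1\bmod k$, and
\begin{equation*}
d=\frac{c'-yc}k,\qquad d'=\frac{xc'-c}k.
\end{equation*}
We claim that $(1+|x|+|y|)C\ll|k|Q$. If $|y|$ exceeds a large constant, the first of these formulas gives $|y|C\asymp|k|Q$. If $y$ is bounded, then $hc'=yd'-d$ gives $C\ll Q$. The same argument applies to $x$, and the claim follows.

By the claim, the product of the smooth weights in $\Phi_\sigma$ is a $P$-inert function of $(c/C,c'/C)$. We separate variables and apply \eqref{hecke}. This writes $\mathcal S(\sigma,z)$ as a combination, of total mass $\preccurlyeq1$, of sums
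\begin{equation}\label{latsum}
\sum_{u'n'\equiv yun\bmod k}\lambda_3(n)\lambda_3(n')U\Big(\frac{zun}C\Big)U'\Big(\frac{zu'n'}C\Big),
\end{equation}
where $1\le u,u'\preccurlyeq1$ and $U,U'$ are $P^{O(1)}$-inert. Detecting the congruence with additive characters, we see that \eqref{latsum} equals
\begin{equation*}
\frac1{|k|}\sum_{v\mid k}\ \sumstar_{b\bmod v}\ \sum_n\lambda_3(n)e\Big(\frac{byun}v\Big)U\Big(\frac{zun}C\Big)\sum_{n'}\lambda_3(n')e\Big(-\frac{bu'n'}v\Big)U'\Big(\frac{zu'n'}C\Big).
\end{equation*}

Note that $(y,k)=1$. We apply Lemma \ref{voronoi} to both inner sums, with the moduli $v/(u,v)$ and $v/(u',v)$. The factors in front have product $\preccurlyeq C^2/v^2$, and the dual sums may be truncated at $n,n'\preccurlyeq v^2/C$. Put $u_0=u/(u,v)$ and $u_0'=u'/(u',v)$. The sum over $b$ becomes the Ramanujan sum $S(0,J;v)$, where
\begin{equation*}
J=\pm(u,v)\overline{yu_0}\,n\pm(u',v)\overline{u_0'}\,n'
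\end{equation*}
and the inverses are taken modulo $v/(u,v)$ and $v/(u',v)$ respectively. Therefore
\begin{equation*}
|S(0,J;v)|\le(v,yu_0u_0'J)=(v,s-ys'),
\end{equation*}
with $s=\pm(u,v)u_0'n$ and $s'=\mp(u',v)u_0n'$. These integers are nonzero and have absolute value at most $B$, for some $B\preccurlyeq v^2/C$.

Since $hk=xy-1$, we have $v\le|k|\ll X^2$. Thus $v^2/C\preccurlyeq C^3/Q^4\preccurlyeq Q^{13/20}$ by \eqref{ranges}. As $\frac{13}{20}\cdot\frac7{32}<\frac3{20}$, the bound \eqref{three} gives $\lambda_3(n)\lambda_3(n')\preccurlyeq Q^{3/20}$ in the dual sums.

It remains to count the pairs $(s,s')$. For $w\mid v$, the lattice
\begin{equation*}
\{(s,s')\in\Z^2:s\equiv ys'\bmod w\}
\end{equation*}
has determinant $w$. It contains $(y,1)$, and it contains $(1,x)$ because $xy\equiv1\bmod k$. These two vectors are linearly independent, since $xy-1=hk\neq0$. Hence the second minimum of the lattice is $\ll X$, and its first minimum is $\gg w/X$. The number of its nonzero points in $[-B,B]^2$ is therefore $\ll(B^2+BX)/w$. It follows that the sum of $(v,s-ys')$ over our pairs is $\ll Q^\epsilon(B^2+BX)$, and so
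\begin{equation*}
\mathcal S(\sigma,z)\preccurlyeq\frac{Q^{3/20}}{|k|}\sum_{v\mid k}\frac{C^2}{v^2}\Big(\frac{v^4}{C^2}+\frac{v^2X}C\Big)\preccurlyeq Q^{3/20}\Big(|k|+\frac{CX}{|k|}\Big).
\end{equation*}

There are $O(HX^2)$ matrices $\sigma$, so $\sum_\sigma|k|\preccurlyeq X^4$. For given $h$ and $k$, the number of pairs $(x,y)$ is $\preccurlyeq1$. This follows from the divisor bound if $xy\neq0$. If $xy=0$, then \eqref{rel} forces $C\ll Q$, so that $X\ll H$. Hence $\sum_\sigma1/|k|\preccurlyeq1$. Using \eqref{ranges} again, we find that the contribution to $\Sigma$ is
\begin{equation}\label{s4}
\preccurlyeq Q^{3/20}(X^4+CX)\preccurlyeq QC\cdot Q^{3/20}\Big(\frac{C^3}{Q^5}+\frac C{Q^2}\Big)\preccurlyeq QC\cdot Q^{-1/5}.
\end{equation}

\smallskip
If $\eta$ is small enough, then \eqref{s1}, \eqref{s2}, \eqref{s3} and \eqref{s4} give $\Sigma\ll P^{O(1)}Q^{1+\eta}C$. By \eqref{cauchy},
\begin{equation*}
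|\mathcal K|^2\ll P^{O(1)}Q^{3-\eta}MC.
\end{equation*}
This is sufficient, since $\rho$ is small compared with $\eta$.

\medskip
{\bf Case II:} $C<Q^{1-\eta}$. The transformation that follows is valid in all ranges, and we shall use it again in Case III. By reciprocity, $e(m\overline c/d)=e(-m\overline d/c)e(m/(cd))$. Poisson summation in $d$ modulo $c$ gives
\begin{equation*}
\sum_{(d,c)=1}V_0\Big(\frac dQ\Big)e\Big(\frac{m\overline c}d\Big)=\frac Qc\sum_{h\in\Z}S(h,-m;c)\int V_0(\xi)\,e\Big(\frac m{cQ\xi}-\frac{hQ\xi}c\Big)d\xi.
\end{equation*}
By \eqref{ranges} we have $m/(cQ)\ll P^2$. So the terms with $|h|>P^3C/Q$ are negligible. For the other $h$, the integral multiplied by $V_1V_2V_3$ is a $P^{O(1)}$-inert function of $(n_1/N_1,n_2/N_2,c/C)$. After separating variables we get, up to a negligible error,
\begin{equation}\label{Kh}
\mathcal K\ll P^{O(1)}\frac QC\sum_{|h|\le P^3C/Q}|\mathcal K_h|,\qquad\mathcal K_h=\sum_{m,c}\alpha_m\beta_cS(h,-m;c).
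\end{equation}
Here $\alpha$ and $\beta$ are still of the form \eqref{alphabeta}, with new $P^{O(1)}$-inert weights that may depend on $h$. In particular \eqref{flat} remains valid.

Consider $h=0$. By \eqref{split} and Lemma \ref{wilton},
\begin{equation*}
\sum_{m\equiv0\bmod g}\alpha_m\ll P^{O(1)}g^{-1/3}M^{1/2}.
\end{equation*}
Since $S(0,m;c)=\sum_{g\mid(c,m)}g\,\mu(c/g)$, we obtain $\mathcal K_0\ll P^{O(1)}M^{1/2}C^{5/3}$. As $C\le Q^2$, the contribution of $h=0$ to \eqref{Kh} is
\begin{equation}\label{zero}
\ll P^{O(1)}QM^{1/2}C^{2/3}\ll P^{O(1)}Q^{3/2-1/6}(MC)^{1/2}.
\end{equation}
In the present case $P^3C/Q<1$, so there are no other terms.

\medskip
{\bf Case III:} $M>Q^{2-3\eta}$. The first two conditions in \eqref{ranges} now force each of $N_1,N_2,C$ to be $Q^{1+O(\eta)}$. In view of \eqref{Kh} and \eqref{zero}, it is enough to prove that
\begin{equation}\label{goal}
\mathcal K_h\preccurlyeq Q^{3-1/12}\qquad\text{for }0<|h|\preccurlyeq1.
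\end{equation}

Put $\nu_j=\lambda_1(n_1)V_1(n_1/N_1)$ if $j=|\ell'|n_1$, and $\nu_j=0$ if $\ell'\nmid j$. After changing the sign of $h$ if necessary,
\begin{equation*}
\mathcal K_h=\sum_{j,c}\nu_j\beta_c\sum_n\lambda_2(n)V_2\Big(\frac n{N_2}\Big)S(h,jn;c).
\end{equation*}
Write $j=gu$ and $c=gv$ with $(u,v)=1$. Opening the Kloosterman sum and applying Lemma \ref{voronoi} modulo $v$, we find that the sum over $n$ equals
\begin{equation*}
\frac{N_2}v\sum_\pm\sum_n\lambda_2(n)V_2^\pm\Big(\frac{nN_2}{v^2}\Big)S(0,h\pm gn\overline u;gv),
\end{equation*}
where $u\overline u\equiv1\bmod v$.

The Ramanujan sum here is $\sum\kappa\,\mu(gv/\kappa)$, taken over the common divisors $\kappa$ of $gv$ and $h\pm gn\overline u$. Write $\kappa=\kappa_0t$ with $\kappa_0=(\kappa,g)$. Then $\kappa_0\mid h$, and we put $g_0=g/\kappa_0$ and $h_0=h/\kappa_0$. The conditions on $t$ are $(t,g_0)=1$, $t\mid v$ and $t\mid h_0u\pm g_0n$. Setting $v=wt$, we obtain
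\begin{equation}\label{KJ}
\mathcal K_h\preccurlyeq Q\sum_\pm\sum_{\kappa_0\mid h}\ \sum_{g\equiv0\bmod\kappa_0}\ \sum_{w\ge1}\frac{|\mathcal J(g,w)|}w,
\end{equation}
where
\begin{equation*}
\mathcal J(g,w)=\sum_{(t,g_0)=1}\beta_{gwt}\sum_{\substack{u,n\ge1,\ (u,wt)=1\\ h_0u\pm g_0n\equiv0\bmod t}}\nu_{gu}\lambda_2(n)V_2^\pm\Big(\frac{nN_2}{w^2t^2}\Big).
\end{equation*}
Let $G=Q^{1/12}$.

Suppose first that $gw>G$. We fix $t$ and detect the congruence with additive characters. For each character, the sum over $u$ is $\preccurlyeq Q^{1/2}$ by Lemma \ref{wilton}. The sum over $n$ is $\preccurlyeq wt/N_2^{1/2}\preccurlyeq Q^{1/2}/g$, by \eqref{three} and partial summation. So these terms contribute to \eqref{KJ}
\begin{equation*}
\preccurlyeq Q^2\sum_{gw>G}\frac1{gw}\sum_t|\beta_{gwt}|\preccurlyeq\frac{Q^2}G\sum_c|\beta_c|\preccurlyeq\frac{Q^3}G.
\end{equation*}

Now suppose that $gw\le G$. We may truncate at $n\preccurlyeq Q$. The congruence becomes the equation $h_0u\pm g_0n=bt$, with $b\preccurlyeq G^2$. We split the sum over $n$ dyadically and separate $n$ from $t$ in $V_2^\pm$. We then remove the condition $(u,t)=1$ by M\"obius inversion, with a variable $z\preccurlyeq Q$ dividing $u$ and $t$. For fixed $b$ and $z$, the sum takes the form
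\begin{equation*}
\int_0^1S_1(h_0\xi)\,S_2(\pm g_0\xi)\,S_3(-b\xi)\,d\xi,
\end{equation*}
where $S_1,S_2,S_3$ are exponential sums over $u,n,t$ respectively. By \eqref{flat}, $S_3\preccurlyeq z^{-1/3}Q^{1/2}$ uniformly, and this includes the case $b=0$. Since $h_0g_0\neq0$, we can apply Cauchy's inequality and Parseval's identity to $S_1$ and $S_2$. Hence
\begin{equation*}
\mathcal J(g,w)\preccurlyeq G^2Q\sum_{z\preccurlyeq Q}z^{-1/3}\Big(\sum_{j\equiv0\bmod z}|\nu_j|^2\Big)^{1/2}\preccurlyeq G^2Q^{5/3},
\end{equation*}
by Cauchy's inequality in $z$ and the divisor bound. These terms contribute $\preccurlyeq G^3Q^{8/3}$ to \eqref{KJ}.

Both contributions are $\preccurlyeq Q^{3-1/12}$, which is \eqref{goal}. This proves Proposition \ref{key}, and with it Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{cor}}\label{seccor}

Fix a nonzero $W\ge0$ as in Theorem \ref{main}, and write
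\begin{equation*}
\langle F\rangle=\frac1{Q^2}\sum_qW\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}F(\chi).
\end{equation*}
By \eqref{flip}, $Z_f(\chi)=2\,\mathrm{Re}\int_0^1\overline\omega_\chi A_f(qY,\chi)\,dY/Y$. For $Y\le1$, the square of $A_f(qY,\chi)$ has length at most $Q^{2+\epsilon}$. Separating variables and applying the large sieve, we get $\langle Z_f^4\rangle\ll Q^\epsilon$, and likewise for $f'$.

Next, $Z_f(\chi)Z_{f'}(\chi)=L(\thalf,f\otimes\chi)\overline{L(\thalf,f'\otimes\chi)}$. The mean of this product over the even primitive characters modulo a prime $q$ is evaluated in \cite{BFKMM, KMS}; see also \cite[Chapter 5]{BFKMMS}. As $q\to\infty$ it tends to a nonzero multiple of $L(1,f\times f')\neq0$ if $f\neq f'$, and it has order $\log q$ if $f=f'$. Keeping only the prime moduli gives $\langle|Z_fZ_{f'}|\rangle\gg1/\log Q$. By Cauchy's inequality,
\begin{equation*}
\langle Z_f^2|Z_{f'}|\rangle\ge\frac{\langle|Z_fZ_{f'}|\rangle^2}{\langle|Z_{f'}|\rangle}\gg Q^{-\epsilon}.
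\end{equation*}
On the other hand, $\langle Z_f^2Z_{f'}\rangle\ll Q^{-\delta}$ by Theorem \ref{main}. Let $\mathcal E$ be the set of characters with $Z_f(\chi)\neq0$ and $\pm Z_{f'}(\chi)>0$. By H\"older's inequality,
\begin{equation*}
Q^{-\epsilon}\ll\thalf\langle Z_f^2(|Z_{f'}|\pm Z_{f'})\rangle=\langle\mathbf 1_{\mathcal E}Z_f^2|Z_{f'}|\rangle\le\langle\mathbf 1_{\mathcal E}\rangle^{1/4}\langle Z_f^4\rangle^{1/2}\langle Z_{f'}^4\rangle^{1/4}.
\end{equation*}
Thus $\langle\mathbf 1_{\mathcal E}\rangle\gg Q^{-\epsilon}$, which is the assertion. \qed

\end{document}
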